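\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\act}[2]{{}^{#1}{#2}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}

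\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\title[Discrete overgroups of lattices]{Discrete overgroups of lattices in subsystem subgroups: on a question of Nori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nori asked when a Zariski dense discrete subgroup $\Gamma$ of a simple Lie group $G$ must be a lattice because it contains a lattice of a smaller group. We prove that two independent commuting long root elements already make $\Gamma$ an arithmetic lattice. This covers the integer points of every subsystem subgroup of rank at least two in a split simply laced group. For $\SL(k,\R)\le\SL(n,\R)$, $k\ge3$, we obtain a positive answer for all non-uniform lattices and all $n$, and for all lattices if $n\le 2k-2$. In particular, a Zariski dense discrete subgroup of $\SL(4,\R)$ containing a cocompact lattice of $\SL(3,\R)$ is a lattice.
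\end{abstract}

\maketitle

\section{Introduction}

A simple Lie group of higher rank has many Zariski dense discrete subgroups, and very few of them are lattices. In 1983 Madhav Nori asked the following question, which is recorded in \cite{CV}. Let $H$ be a real algebraic subgroup of a semisimple group $G$, and let $\Gamma\le G$ be a Zariski dense discrete subgroup that meets $H$ in a lattice. Under what conditions must $\Gamma$ be a lattice in $G$?

We study this question for subsystem subgroups, the model case being the upper left block $\SL(k,\R)$ in $\SL(n,\R)$. The closest earlier results are the following.

\begin{itemize}
\item The answer is positive if $G$ is simple of higher rank and $H$ is the unipotent radical of a proper parabolic subgroup. This was a conjecture of Margulis. Many cases are due to Oh \cite{Oh} (see also \cite{BO}), and the general case is due to Benoist and Miquel \cite{BM}.

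\item Less is needed if $\Gamma$ is known in advance to lie in $G(\Z)$. Venkataramana \cite{Ven} gave finite index criteria that involve only a few unipotent elements. In $\Sp(2m,\Z)$, two independent commuting transvections suffice; see \cite{SV}, \cite[Proposition 4.1]{MS} and \cite{BDN}.

\item Chatterji and Venkataramana \cite{CV} obtained a positive answer for a number of non-uniform lattices of higher rank. Their main example is $\SL(3,\Z)$ in $\SL(n,\R)$. They also proved superrigidity of $\Gamma$ for certain large $H$. To our knowledge, finiteness of the covolume has remained open for cocompact lattices, already for $\SL(3,\R)\le\SL(4,\R)$.

\item Some condition on the embedding is necessary. Danciger, Gu\'eritaud and Kassel \cite{DGK} constructed Zariski dense discrete subgroups of infinite covolume that contain a lattice of a simple group of higher rank.
\end{itemize}

Our first theorem replaces the lattice in a unipotent radical by just two commuting long root elements. For comparison, in type $E_8$ such a radical has dimension at least $57$. No rational structure is assumed.

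Our second theorem settles Nori's question for $\SL(k,\R)\le\SL(n,\R)$ with $n\le 2k-2$. For larger $n$ it settles the question for all non-uniform lattices with $k\ge3$, and for all cocompact ones outside two families, which are listed in Section~\ref{examples}. We do not know the answer for those two families when $n\ge 2k-1$.

The method comes from Gvozdevsky's $2A_1$-proof \cite{Gv}, which develops a remark in \cite{VG} and was designed for Chevalley groups over rings. It has three steps. One replaces an arbitrary element of the overgroup by a root element. Then one conjugates by it a product of two commuting root elements, with coefficients chosen so that the result lies in a parabolic subgroup. Finally, a commutator gives an element of the unipotent radical. In a discrete group only rational ratios of coefficients are available, and we show that discreteness forces the required ratio to be rational. The idea of deriving rationality from discreteness goes back to Selberg; see \cite{BO}.

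The second proof follows the same plan, but there may be no root elements. An element of small rank takes their place, and the parabolic subgroup is reached by means of Ratner's theorem. The use of that theorem in questions of this kind goes back to \cite{Oh}. Both proofs end with an application of \cite{BM}.

\section{Basic notation}

\subsection{Groups and Lie algebras}
Let $G$ be the group of real points of a connected absolutely almost simple algebraic group over $\R$. Let $\g$ be its Lie algebra, and $\Phi$ the root system of $\g_\C$. Throughout, $\Gamma$ is a Zariski dense discrete subgroup of $G$. We write $\act{g}{x}$ both for conjugation and for the adjoint action, and we put $[a,b]=aba^{-1}b^{-1}$ in a group.

\subsection{Long root elements}\label{roots}
Given a maximal torus of $G_\C$, we denote by $e_\alpha$ the root vectors of a Chevalley basis, and put $h_\alpha=[e_\alpha,e_{-\alpha}]$. Let $(\,\cdot\,,\cdot\,)$ be the multiple of the Killing form for which $(e_\alpha,e_{-\alpha})=1$ when $\alpha$ is long. A \emph{long root vector} is an element $l\in\g$ conjugate over $\C$ to $e_\alpha$ with $\alpha$ long, and then $\exp l$ is a \emph{long root element}. The Chevalley relations give
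\begin{equation}\label{tandem}
[l,[l,x]]=-2(l,x)l,\qquad \act{\exp l}{x}=x+[l,x]-(l,x)l\qquad(x\in\g).
\end{equation}

Each long root vector spans the highest root space of a Borel subgroup of $G_\C$, and two Borel subgroups share a maximal torus. Hence any two long root vectors $e,f$ are multiples of $e_\alpha,e_\beta$ for a suitable torus and long roots $\alpha,\beta$. We have $(e,f)\ne0$ exactly when $\beta=-\alpha$.

The stabiliser $P_e$ of the line $\R e$ is a parabolic subgroup. Let $\fu_e$ be the Lie algebra of its unipotent radical; the centre of $\fu_e$ is $\R e$. If $(e,f)\ne0$, put $f_0=f/(e,f)$. Then $e$, $[e,f_0]$, $f_0$ is an $\mathfrak{sl}_2$-triple. It defines a grading $\g=\g_{-2}\oplus\dots\oplus\g_2$ with
$$
\g_2=\R e,\qquad \g_{-2}=\R f,\qquad \fu_e=\g_1\oplus\g_2,\qquad \g_1=\fu_e\cap f^\perp .
$$
The element $w=w(e,f)=\exp(e)\exp(-f_0)\exp(e)$ does not change when $f$ is rescaled, and
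\begin{equation}\label{weyl}
\act{w}{e}=-f_0,\qquad \act{w}{x}=-[f_0,x]\quad(x\in\g_1).
\end{equation}

\subsection{Block subgroups}
For subspaces $A,B\subseteq\R^n$ we set
$$
Q(A,B)=\{g\in\SL(n,\R)\colon (g-1)A=0,\ (g-1)\R^n\subseteq B\}.
$$
Clearly $Q(A,B)\cap Q(A',B')=Q(A+A',B\cap B')$. If $\R^n=A\oplus B$, then $Q(A,B)\cong\SL(B)$, and we call it a \emph{block subgroup of size} $\dim B$.

\subsection{Lattices}
We use the following known results.

\begin{enumerate}
\item[(L1)] (Malcev, see \cite[Chapter II]{Rag}.) A discrete subgroup $\Lambda$ of a real unipotent group is a lattice in its Zariski closure $U$. The vectors $x\in\Lie U$ with $\exp(mx)\in\Lambda$ for some integer $m\ge1$ form a Lie algebra over $\Q$.

\item[(L2)] (Borel, see \cite[Chapter V]{Rag}.) A lattice in $\SL(m,\R)$ is Zariski dense.

\item[(L3)] (\cite[Theorem 1.13]{Rag}.) If a discrete subgroup $\Lambda$ of a Lie group meets a closed subgroup $L$ in a lattice, then $\Lambda L$ is closed.

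\item[(L4)] (Auslander, see \cite[Theorem 8.24]{Rag}.) Let $\pi$ be the quotient map of a Lie group by a closed connected solvable normal subgroup. If $\Lambda$ is a discrete subgroup, then the identity component of $\overline{\pi(\Lambda)}$ is solvable.

\item[(L5)] (Ratner \cite{Rat}.) Let $\Lambda$ be a lattice in a connected linear Lie group $H$, and let $S\le H$ be generated by unipotent one-parameter subgroups. Then $\overline{\Lambda S}=\Lambda L$ for a closed connected subgroup $L\ge S$ in which $\Lambda\cap L$ is a lattice.

\item[(L6)] (Margulis \cite{Mar}, see also \cite{Mor}.) Let $\Lambda$ be a lattice in $H=\SL(k,\R)$, $k\ge3$. Then $H$ has a structure over a number field $F\subset\R$ that is compact at the other archimedean places and whose integer points are commensurable with $\Lambda$. If $\Lambda$ is cocompact, this $F$-group is anisotropic. Otherwise it is isotropic and $F=\Q$.

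\item[(L7)] (Shah \cite[Proposition 3.2]{Shah}, applied to the restriction of scalars.) In the situation of (L6), the group $L$ of (L5) is the identity component of the group of real points of the smallest $F$-subgroup containing $S$.

\item[(L8)] (Benoist and Miquel \cite{BM}.) Let $G$ have real rank at least $2$. If $\Gamma$ meets the unipotent radical of a proper real parabolic subgroup in a lattice, then $\Gamma$ is a non-uniform arithmetic lattice in $G$.
\end{enumerate}

\begin{lem}\label{cap}
Let a discrete subgroup $\Lambda\le\SL(n,\R)$ meet each of two closed connected subgroups $L_1,L_2$ in a lattice. If $T=L_1\cap L_2$ is generated by unipotent one-parameter subgroups, then $\Lambda\cap T$ is a lattice in $T$.
\end{lem}
\begin{proof}
Apply (L5) to $T\le L_1$. The resulting group $L\le L_1$ lies in $\Lambda L_2$ by (L3). Hence the closed subgroup $L\cap L_2$ has countable index in the connected group $L$. So $L\le L_2$, that is, $L=T$.
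\end{proof}

\section{The statement of the main results}

\subsection{Two root elements}

\begin{thm}\label{two}
Let $\Gamma$ be a Zariski dense discrete subgroup of an absolutely almost simple real algebraic group $G$. Suppose that $\Gamma$ contains $\exp e$ and $\exp e'$, where $e,e'$ are linearly independent commuting long root vectors. Then $\Gamma$ is a non-uniform arithmetic lattice in $G$.
\end{thm}

One root element is not enough: the Zariski dense subgroups of infinite index in $\Sp(4,\Z)$ from \cite{BT} contain transvections.

\begin{cor}
Let $G$ be split, and let $\Delta\subseteq\Phi$ be a subsystem that contains two non-proportional long roots. Let $E(\Delta,\Z)$ be generated by the elements $\exp e_\alpha$, $\alpha\in\Delta$. Then every Zariski dense discrete subgroup of $G$ containing a finite index subgroup of $E(\Delta,\Z)$ is an arithmetic lattice.
\end{cor}
\begin{proof}
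After a change of sign the two roots form an angle of at most $\pi/2$, so their root vectors commute.
\end{proof}

\subsection{Arbitrary lattices in a block subgroup}

\begin{thm}\label{block}
Let $3\le k<n$, and let $H\le\SL(n,\R)$ be a block subgroup of size $k$. Let $\Gamma\le\SL(n,\R)$ be a Zariski dense discrete subgroup such that $\Lambda=\Gamma\cap H$ is a lattice in $H$. Then $\Gamma$ is a lattice in $\SL(n,\R)$ in each of the following cases:
\begin{enumerate}
\item $n\le 2k-2$;
\item $\Gamma$ contains an element $g\ne1$ with $\rk(g-1)\le k-2$;
\item $\Lambda$ is not cocompact.
\end{enumerate}
\end{thm}

In particular, the answer to Nori's question is positive for every lattice in $\SL(n-1,\R)\le\SL(n,\R)$, $n\ge4$.

\section{Tandems}

A pair $(\exp l,l)$, where $l$ is a long root vector, is called a \emph{tandem} in \cite{Gv}. One computes with the second component and keeps the first one inside the overgroup. Accordingly, let $\cN$ be the set of nilpotent $x\in\g$ such that $\exp(mx)\in\Gamma$ for some integer $m\ge1$. This set is stable under $\Gamma$ and under multiplication by rational numbers. The next lemma follows from (L1).

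\begin{lem}\label{malcev}
Let $\fn\le\g$ be a subalgebra that consists of nilpotent elements. Then $\cN\cap\fn$ is a Lie algebra over $\Q$. If it spans $\fn$ over $\R$, then $\Gamma$ meets $\exp\fn$ in a lattice.
\end{lem}

Let $e\in\cN$ be a long root vector. We call $x\in\cN$ a \emph{companion} of $e$ if $[e,x]=0$ and $(\ad y)^3=0$ for all $y\in\R e+\R x$. In this case every element of $\Q e+\Q x$ is a companion of $e$.

\begin{lem}\label{rational}
Let $e,l\in\cN$ be long root vectors with $(l,e)\ne0$, and let $x$ be a companion of $e$. Then $(l,x)/(l,e)\in\Q$.
\end{lem}
\begin{proof}
After rescaling, we may assume that $\exp e$, $\exp x$ and $\exp l$ are in $\Gamma$. Take $y\in\Z e+\Z x$, and put $l'=\act{\exp y}{l}$. Then $\exp l'\in\Gamma$ and $l'=l+[y,l]+\frac12[y,[y,l]]$. By invariance of the form and \eqref{tandem},
$$
(l,l')=\tfrac12(l,[y,[y,l]])=\tfrac12(y,[l,[l,y]])=-(l,y)^2 .
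$$
If $c=(l,l')$ is not zero, then $\exp l$ and $\exp l'$ are the images of
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$
under a homomorphism $\SL(2,\R)\to G$ with finite kernel. These matrices therefore generate a discrete group, and Shimizu's lemma \cite{Shi} gives $|c|\ge1$. Thus the subgroup $\Z(l,e)+\Z(l,x)$ of $\R$ is discrete.
\end{proof}

\section{Bitandems}

The orthogonal case of the next proposition uses the construction of a \emph{special bitandem} from \cite{Gv}.

\begin{prop}\label{extract}
Let $e,e'$ be as in Theorem \ref{two}. Then $e$ has a companion in $\fu_e\setminus\R e$.
\end{prop}
\begin{proof}
Choose a torus for which $e,e'$ are multiples of $e_\alpha,e_\beta$. The angle between $\alpha$ and $\beta$ is $\pi/3$ or $\pi/2$.

In the first case $e'\in\fu_e$. Moreover, $\beta-\alpha$ is a long root, and conjugation by $\exp(te_{\beta-\alpha})$ shows that all non-zero elements of $\R e+\R e'$ are long root vectors. So $e'$ is the required companion.

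Now let $\alpha\perp\beta$. Consider the bigrading of $\g_\C$ by $(h_\alpha,h_\beta)$. The vectors $e_{\pm\alpha}$ and $e_{\pm\beta}$ have bidegrees $(\pm2,0)$ and $(0,\pm2)$. The other basis vectors have bidegrees $(i,j)$ with $|i|,|j|\le1$. So the total degree lies between $-2$ and $2$. The component $\fs$ of total degree $2$ is abelian, and $(\ad y)^3=0$ for $y\in\fs$. Hence all elements of $\cN\cap\fs$, including $e'$, are companions of $e$.

The operator $\ad e\,\ad e'=\ad e'\,\ad e$ kills $e_{-\alpha}$ and $e_{-\beta}$, so its image has bidegree $(1,1)$. We check that it is not zero. The roots that are not orthogonal to $\alpha$ span a subspace invariant under the Weyl group, and hence the whole space. So one of them, say $\mu$, is not orthogonal to $\beta$ either. Applying the reflections in $\alpha$ and $\beta$, we may assume that $e_\mu$ has bidegree $(-1,-1)$. Then $[e,[e',e_\mu]]\ne0$.

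The $G$-orbit of $e$ spans $\g$. By Zariski density there is $\gamma\in\Gamma$ such that $l=\act{\gamma}{e}$ satisfies
$$
(l,e)\ne0,\qquad [e,[e',l]]\ne0 .
$$
By Lemma \ref{rational}, $c=(l,e')/(l,e)$ is rational, so $y=e'-ce\in\cN$. Since $(l,y)=0$, the last term in \eqref{tandem} vanishes:
$$
y_1=\act{\exp l}{y}=y+[l,y]\in\cN .
$$
As $y$ has total degree $2$, the vector $y_1$ lies in the parabolic subalgebra of non-negative total degree. The space $\fs$ is an ideal of this subalgebra and lies in its nilradical. Hence $\R y_1+(\fs\cap\g)$ is a subalgebra that consists of nilpotent elements. By Lemma \ref{malcev}, the set $\cN$ contains
$$
[y_1,e]=[e,[y,l]]=[e,[e',l]]+2(l,e')e .
$$
This vector lies in $\fs\cap\fu_e$ and is not a multiple of $e$.
\end{proof}

\section{Finishing the proof of Theorem \ref{two}}

For a long root vector $e\in\cN$, let $\fv_e$ be the real span of those companions of $e$ that lie in $\fu_e$. Then $e\in\fv_e$, and $\act{\gamma}{\fv_e}=\fv_f$ for $\gamma\in\Gamma$ and $f=\act{\gamma}{e}$.

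\begin{lem}\label{invariant}
The space $\fv_e\otimes\C$ is stable under $P_e(\C)$.
\end{lem}
\begin{proof}
Let $\gamma\in\Gamma$ and $f=\act{\gamma}{e}$, and suppose that $(e,f)\ne0$. We first show that $w=w(e,f)$ maps $\fv_e$ to $\fv_f$.

Let $x\in\fu_e$ be a companion of $e$. By Lemma \ref{rational}, the vector
$$
x'=x-\frac{(f,x)}{(f,e)}\,e\in\g_1
$$
is again a companion. We have $(\ad f)^2x'=0$ and $(\ad x')^3f=0$. Hence the algebra generated by $f$ and $x'$ is spanned by $f$, $x'$, $[x',f]$ and $[x',[x',f]]$, and is nilpotent. Its generators are nilpotent elements, so by Lie's theorem all its elements are. Lemma \ref{malcev} now gives $[f,x']\in\cN$.

By \eqref{weyl}, $w$ maps $\R e+\R x'$ onto $\R f+\R[f,x']$. Therefore $[f,x']$ is a companion of $f$ lying in $\fu_f$, and $\act{w}{x}\in\fv_f$.

Thus $g^{-1}w(e,\act{g}{e})$ stabilises $\fv_e\otimes\C$ for all $g\in\Gamma$ with $(e,\act{g}{e})\ne0$. By Zariski density, the same holds for all $g\in G(\C)$ with $(e,\act{g}{e})\ne0$. Replacing $g$ by $gp$, where $p\in P_e(\C)$, does not change $w(e,\act{g}{e})$. Hence $p$ stabilises $\fv_e\otimes\C$.
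\end{proof}

Now let $e,e'$ be as in Theorem \ref{two}. Choose positive roots so that $e$ is a highest root vector.

If $\Phi$ is not of type $A$, then $P_e$ is a maximal parabolic subgroup, and it acts irreducibly on $(\fu_e/\R e)\otimes\C$. In type $A$ this module is a sum of two non-isomorphic irreducible ones. Their preimages in $\fu_e\otimes\C$ are the first row and the last column of the strictly upper triangular matrices.

So in all cases, Proposition \ref{extract} and Lemma \ref{invariant} show that $\fv_e\otimes\C$ is the nilradical of a proper parabolic subalgebra. That subalgebra is the normaliser of $\fv_e\otimes\C$, so it is defined over $\R$. By Lemma \ref{malcev}, $\Gamma$ meets $\exp\fv_e$ in a lattice.

Finally, the real parabolic subgroups $P_e$ and $P_{e'}$ are distinct. They are not opposite, because $\exp e\in P_{e'}$. Hence $G$ has real rank at least $2$, and (L8) applies. \qed

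\section{Admissible flags}\label{flags}

From now on we are in the setting of Theorem \ref{block}, so $G=\SL(n,\R)$. We may assume that $H=Q(W,V)$, where $V$ and $W$ are spanned by the standard basis vectors $v_1,\dots,v_k$ and $w_1,\dots,w_r$ respectively, and $n=k+r$. A star denotes the dual basis. In Sections \ref{flags}--\ref{uniform} we assume that $n\le2k-2$, that is,
$$
1\le r\le k-2 .
$$

Let $A\subseteq B\subseteq\R^n$ be subspaces with $p=\dim A$, $q=\codim B$ and $q\le p\le r$. Let $\Omega$ be the set of $g\in G$ such that
$$
A\cap gW=0,\qquad B+gV=\R^n,\qquad (A+gW)+(B\cap gV)=\R^n .
$$
It is Zariski open, and is stable under left multiplication by the stabiliser $P$ of the flag $A\subseteq B$. It is not empty, because all flags of a given type are conjugate and $g=1$ works for
$$
A=\langle v_j+w_j\colon j\le p\rangle,\qquad B=\bigcap_{j\le q}\ker(v_j^*-w_j^*).
$$

If $p=q$ and $g\in\Omega$, then $A+gW$ and $B\cap gV$ are complementary. Hence
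$$
S_g=Q(A,B)\cap\act{g}{H}=Q(A+gW,B\cap gV)
$$
is a block subgroup of size $k-p\ge2$. We call the flag \emph{admissible} if $1\le p=q\le r$ and $\Gamma\cap S_\gamma$ is a lattice in $S_\gamma$ for every $\gamma\in\Gamma\cap\Omega$.

\begin{prop}\label{admissible}
If there is an admissible flag, then $\Gamma$ is a lattice in $G$.
\end{prop}
\begin{proof}
Put $Q=Q(A,B)$, and let $U$ be the unipotent radical of $P$. By (L8) it suffices to show that $\Gamma\cap U$ is a lattice in $U$.

Fix $\gamma\in\Gamma\cap\Omega$, and put $S=S_\gamma$ and $Y=B\cap\gamma V$. Write $A+\gamma W=A\oplus D_0\oplus C$, where $A\oplus D_0=B\cap(A+\gamma W)$, and put $D=Y\oplus D_0$. Then $B=A\oplus D$ and $\dim D_0=r-p$. We have $Q=U\rtimes M$, where $M=Q(A+C,D)\cong\SL(D)$ contains $S$. Let $\fm=\Lie M$ and
$$
\fu=\Lie U=\Hom(D,A)\oplus\Hom(C,D)\oplus\Hom(C,A).
$$
The first two summands form $[\fm,\fu]$, and their bracket is the third one.

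(1) \emph{The group $\Gamma\cap Q$ is Zariski dense in $Q$.} By (L2), the Lie algebra of its Zariski closure contains $\Lie S_g$ for all $g\in\Gamma\cap\Omega$. This is a closed condition on $g\in\Omega$, so it holds on all of $\Omega$. The span of the algebras $\Lie S_g$, $g\in\Omega$, is $P$-invariant and contains $\Lie S$. Hence it contains $\fm$, and then also $\fu$.

(2) \emph{The projection $\Gamma_M$ of $\Gamma\cap Q$ to $M$ is discrete.} The Lie algebra of its closure is solvable by (L4). By (1) it is an ideal of $\fm$, so it is zero.

(3) \emph{Extraction of unipotent elements.} For $m$ in a non-empty Zariski open set $M_0\subseteq M$, the spaces $D_0+mD_0$ and $Y\cap mY$ have dimensions $2(r-p)$ and $k-r$ and are complementary in $D$. A suitable signed permutation of a basis is an example of such an $m$. For $m\in M_0$, the group $T_m=S\cap\act{m}{S}$ is therefore a block subgroup of size $k-r\ge2$.

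Let $um\in\Gamma$, where $u\in U$ and $m\in M_0$. The group $\Gamma$ meets $S$ and $\act{um}{S}$ in lattices. These project to lattices in $S$ and $\act{m}{S}$, which by (2) have finite index in $\Gamma_M\cap S$ and $\Gamma_M\cap\act{m}{S}$. By Lemma \ref{cap}, $\Gamma_M\cap T_m$ is a lattice in $T_m$. So for all $t$ in a finite index subgroup of it, the lift $t\in S$ and the lift $\act{u}{t}\in\act{um}{S}$ both belong to $\Gamma$. Consequently,
$$
[u,t]\in\Gamma\cap U .
$$

Let $\fu^*$ be the Lie algebra of the Zariski closure of $\Gamma\cap U$. Using (L2) and differentiating in $t$, we get $\act{u}{x}-x\in\fu^*$ for all $x\in\Lie T_m$. This is a closed condition on $(u,m)\in U\times M_0$, so by (1) it holds for all such pairs. Hence $[\fu,\Lie T_m]\subseteq\fu^*$.

By (1), the space $\fu^*$ is $M$-invariant. The simple algebra $\fm$ acts on $\fu/\fu^*$ with non-zero kernel, and therefore trivially. Since $[\fm,\fu]$ generates $\fu$, we obtain $\fu^*=\fu$. It remains to apply (L1).
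\end{proof}

\section{The case of a non-uniform lattice}

The following lemma does not use the inequality $r\le k-2$.

\begin{lem}\label{cusp}
If $\Lambda$ is not cocompact, then there is a flag $A\subseteq B$ with $1\le\dim A=\codim B\le k/2$ such that $\Gamma$ meets the abelian group $Q(B,A)=1+\Hom(\R^n/B,A)$ in a lattice.
\end{lem}
\begin{proof}
Use the $\Q$-structure on $H$ given by (L6). A minimal parabolic $\Q$-subgroup is proper and is conjugate to its opposite. Over $\R$ it is the stabiliser of a flag in $V$. The first term $A$ and the last proper term $B_0$ of this flag thus satisfy $\dim A=\dim V/B_0$. The centre of the unipotent radical is defined over $\Q$ and equals $Q(B_0+W,A)$. We take $B=B_0+W$.
\end{proof}

\begin{prop}\label{nonuniform}
If $\Lambda$ is not cocompact, then $\Gamma$ is a lattice in $G$.
\end{prop}
\begin{proof}
Choose a flag as in Lemma \ref{cusp} with $p=\dim A$ minimal. Suppose that $p>r$. For a suitable $\gamma\in\Gamma$, both $\dim(A\cap\gamma V)$ and $\codim(B+\gamma W)$ equal $p-r$. By Lemma \ref{cap}, $\Gamma$ meets
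$$
Q(B,A)\cap\act{\gamma}{H}=Q(B+\gamma W,A\cap\gamma V)
$$
in a lattice. This contradicts minimality, so $p\le r$.

We show that the flag is admissible. Let $\gamma\in\Gamma\cap\Omega$, and apply (L5) to $S_\gamma\le\act{\gamma}{H}$. The resulting connected group $L$ lies in the closure of $\Gamma Q(A,B)$.

The group $Q(A,B)$ centralises $Q(B,A)$. So for $z\in\Gamma\cap Q(B,A)$, the map $g\mapsto\act{g}{z}$ sends this closure into the discrete set $\Gamma$, and is constant on $L$. Hence $L$ centralises $Q(B,A)$. This means that each $g\in L$ acts on $A$ and on $\R^n/B$ by the same scalar.

That scalar is $1$, because
$$
(g-1)A\subseteq A\cap\gamma V\subseteq(A+\gamma W)\cap(B\cap\gamma V)=0 .
$$
Thus $L=S_\gamma$, and $\Gamma$ meets $S_\gamma$ in a lattice. Now apply Proposition \ref{admissible}.
\end{proof}

\section{The case of a cocompact lattice}\label{uniform}

Here $\Lambda$ has no unipotent elements, and we take the flag from an unbounded direction in a Dirichlet domain of $\Gamma$.

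\begin{lem}\label{ray}
Suppose that $\Lambda$ is cocompact in $H$ and that $\Gamma$ is not cocompact in $G$. Then there is a flag $A\subseteq B$ with $p=\dim A\le r$, $q=\codim B\le r$ and $p+q>0$ such that
$$
gA\cap V=0\quad\text{and}\quad gB+W=\R^n\qquad\text{for all } g\in Z=\overline{\Gamma\, Q(A,B)} .
$$
\end{lem}
\begin{proof}
Let $o$ be the base point of the symmetric space $G/\SO(n)$. Normalise the metric so that $d(o,\exp(\eta)o)^2=\operatorname{tr}\eta^2$ for symmetric traceless $\eta$. The Dirichlet domain
$$
\{x\colon d(x,o)\le d(x,\gamma o)\text{ for all }\gamma\in\Gamma\}
$$
is closed, unbounded and star-shaped with respect to $o$. So it contains a unit speed ray $\exp(t\xi)o$, $t\ge0$, with $\xi$ symmetric. The Busemann function $b(x)=\lim_{t\to\infty}\bigl(d(x,\exp(t\xi)o)-t\bigr)$ is then non-negative on $\Gamma o$.

Let $x_1,\dots,x_n$ be an orthonormal eigenbasis of $\xi$ with eigenvalues $\xi_1\ge\dots\ge\xi_n$. For $i<n$ put
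$$
a_i=\xi_i-\xi_{i+1},\qquad A_i=\langle x_1,\dots,x_i\rangle,\qquad \omega_i=x_1\wedge\dots\wedge x_i .
$$
We have the standard formula
$$
\varphi(g):=\exp b(g^{-1}o)=\prod_{i<n}\|g\omega_i\|^{a_i}.
$$
Indeed, in the basis $(x_i)$ both sides are invariant under $\SO(n)$ on the left and under upper unitriangular matrices on the right, and they agree on positive diagonal matrices. Thus $\varphi\ge1$ on $\Gamma$. Since $H/\Lambda$ is compact, there is $\varepsilon>0$ such that $\varphi\ge\varepsilon$ on $H\Gamma$.

We claim that if $\varphi\ge\varepsilon$ on a coset $Hg$ and $a_i>0$, then
\begin{equation}\label{either}
gA_i\cap V=0\qquad\text{or}\qquad gA_i+W=\R^n .
\end{equation}
Suppose not. Take a non-zero vector $y\in gA_i\cap V$ and a non-zero functional $\psi$ that vanishes on $gA_i+W$. Choose a basis $y_1=y,y_2,\dots,y_k$ of $V$ with $y_1,\dots,y_{k-1}\in\ker\psi$. Let $h_t\in H$ be $\operatorname{diag}(t^{-1},1,\dots,1,t)$ in this basis, and let $t\to\infty$.

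For $j\le i$ the vector $h_tg\omega_j$ stays bounded, because $gA_j\subseteq\ker\psi$. For $j\ge i$ it stays bounded, because $y\in gA_j$. For $j=i$ both reasons apply, and it tends to zero. So $\varphi(h_tg)\to0$, which proves the claim.

The first alternative in \eqref{either} requires $i\le r$, and the second requires $i\ge k$. Taking $g=1$, we get $a_i=0$ for $r<i<k$. Let $A=A_i$ for the largest $i\le r$ with $a_i>0$, or $A=0$ if there is none. Let $B=A_i$ for the smallest $i\ge k$ with $a_i>0$, or $B=\R^n$ if there is none. Then $p+q>0$, as $\xi\ne0$.

The group $Q(A,B)$ fixes every $\omega_i$ with $a_i>0$. Hence $\varphi\ge\varepsilon$ on $HZ$, and \eqref{either} gives the result.
\end{proof}

The automorphism $g\mapsto(g^{T})^{-1}$ preserves $H$. It replaces the flag $A\subseteq B$ by $B^\perp\subseteq A^\perp$, and it interchanges the two conclusions of Lemma \ref{ray}. So we may assume that $p\ge q$, and in particular that $p\ge1$.

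\begin{lem}\label{fix}
In this situation, let $\gamma\in\Gamma$ and $\K\in\{\R,\C\}$. Let $\R^n=X\oplus X'$, where $X\subseteq\gamma V$ is equipped with the structure of a $\K$-space of dimension $k-p$. Let $\SL_\K(X)$ act trivially on $X'$. If $\SL_\K(X)\subseteq Z$, then this group fixes $A$ pointwise.
\end{lem}
\begin{proof}
Suppose that $x\in A\setminus X'$. Choose $\psi\colon\R^n\to\K$ that vanishes on $X'$, is $\K$-linear on $X$, and satisfies $\psi(x)=1$. Put $X_0=X\cap\ker\psi$, $A_0=A\cap\ker\psi$ and $\kappa=\dim_\R\K$.

By Lemma \ref{ray} we have $A\cap\gamma V=0$, so $X_0\cap A_0=0$. Therefore
$$
\dim_\R(X_0+A_0)\ge\kappa(k-p-1)+p-\kappa=p+\kappa(k-p-2)\ge k-2\ge r .
$$
By Zariski density, there is $\delta\in\Gamma$ with $X_0+A_0+\delta V=\R^n$. Choose $y\in X_0$ and $a\in A_0$ such that $x+a+y\in\delta V$.

The transvection $\tau\colon z\mapsto z+\psi(z)y$ belongs to $\SL_\K(X)$. It maps the non-zero vector $x+a\in A$ to $x+a+y$. So $\delta^{-1}\tau\in Z$ and $\delta^{-1}\tau A\cap V\ne0$, which contradicts Lemma \ref{ray}.
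\end{proof}

\begin{prop}\label{cocompact}
If $\Lambda$ is cocompact, then $\Gamma$ is a lattice in $G$.
\end{prop}
\begin{proof}
If $\Gamma$ is cocompact, there is nothing to prove. Otherwise take the flag above. By Proposition \ref{admissible}, it suffices to show that it is admissible.

Let $\gamma\in\Gamma\cap\Omega$. Choose a subspace $Y\subseteq B\cap\gamma V$ that is complementary to $A+\gamma W$ in $\R^n$. Then $S=Q(A+\gamma W,Y)$ is a block subgroup of size $k-p\ge2$, contained in $Q(A,B)\cap\act{\gamma}{H}$. Apply (L5)--(L7) to $S$ and the lattice $\act{\gamma}{\Lambda}\le\act{\gamma}{H}$.

The resulting group $L$ lies in $Z$. The corresponding $F$-group is generated over $\C$ by the conjugates of $S_\C$ under $\Aut(\C/F)$, so it is perfect. It is reductive, because the ambient $F$-group is anisotropic. Thus $L$ is semisimple. We prove that $L=S$.

(1) \emph{A connected semisimple group $L'$ with $S\le L'\le\act{\gamma}{H}$ that fixes $A$ pointwise equals $S$.} It fixes $A+\gamma W$ pointwise, and this space has an $L'$-invariant complement. The only $S$-invariant complement is $Y$. Hence $L'\le S$.

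(2) \emph{The group $S$ is normal in $L$.} By Lemma \ref{fix}, every $L$-conjugate of $S$ fixes $A$ pointwise. Apply (1) to the normal closure of $S$ in $L$.

(3) \emph{There are no other simple factors.} By (2), the simple ideals of $(\Lie L)_\C$ are exactly the images of $(\Lie S)_\C$ under the action of $\Aut(\C/F)$ given by the $F$-structure. Every semilinear automorphism of $\mathfrak{sl}(k,\C)$ is composed of a field automorphism, a conjugation and possibly the map $x\mapsto-x^T$. So each simple ideal has the form $\mathfrak{sl}(Y')$, where $Y'\subseteq(\gamma V)_\C$ has dimension $k-p$, and it acts trivially on a complement of $Y'$. By Schur's lemma, the other ideals act trivially on $Y'$.

If the ideal is stable under complex conjugation, then $Y'$ and its complement are real. The corresponding factor of $L$ is then a block subgroup of size $k-p$. Otherwise the ideal and its conjugate give a factor $\SL_\C(X)$, where $X=(Y'+\overline{Y'})\cap\R^n\cong\C^{k-p}$. In both cases Lemma \ref{fix} shows that the factor fixes $A$ pointwise. By (1), $L=S$.

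We have shown that, for every choice of $Y$, the group $S$ is defined over $F$ and meets $\Gamma$ in a lattice. If $p>q$, there are uncountably many choices of $Y$, but only countably many $F$-subgroups. Hence $p=q$ and $S=S_\gamma$, so the flag is admissible.
\end{proof}

\section{Reduction lemma}

We now drop the assumption $r\le k-2$. Conjugating $H$ by an element of small rank keeps us inside a slightly larger block.

\begin{lem}\label{reduction}
Let $g_0\in\Gamma$ and $\rho=\rk(g_0-1)$, and suppose that $1\le\rho\le\min(k-2,r)$. Then there is a block subgroup $H'\ge H$ of size $k+\rho$ in which $\Gamma\cap H'$ is Zariski dense.
\end{lem}
\begin{proof}
For a conjugate $g$ of $g_0$, let $I$ and $J$ be the image and the kernel of $g-1$. Let $W_1$ be the projection of $I$ to $W$ along $V$. Consider the Zariski open conditions
\begin{equation}\label{generic}
V+J=\R^n,\qquad W\cap I=0,\qquad W_1\oplus J=\R^n .
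\end{equation}
The $\GL(n,\R)$-orbit of the pair $(I,J)$ is determined by $t=\dim(I\cap J)$. Conditions \eqref{generic} hold for the representative
$$
I=\langle v_j+w_j\colon j\le\rho\rangle,\qquad
J=\bigcap_{j\le t}\ker(w_j^*-v_j^*)\cap\bigcap_{t<j\le\rho}\ker(w_j^*+v_j^*).
$$
By Zariski density, they hold for some $\Gamma$-conjugate $g$ of $g_0$.

Put $V'=V+I=V\oplus W_1$. Then $\R^n=V'\oplus(W\cap J)$. So $H'=Q(W\cap J,V')$ is a block subgroup of size $k+\rho$ that contains $H$ and $g$. From \eqref{generic} we also get
$$
V+gV=V',\qquad W_1\cap gW_1=0 .
$$

Let $\mathfrak a\le\mathfrak{sl}(V')$ be the Lie algebra of the Zariski closure of $\Gamma\cap H'$. By (L2), it contains $\fh=\Lie H$ and $\act{g}{\fh}$. Since $k\ge3$, the $\fh$-module $\mathfrak{sl}(V')$ has four isotypic components: $\fh$, its centraliser, $\Hom(V,W_1)$ and $\Hom(W_1,V)$. The algebra $\mathfrak a$ is the sum of its intersections with them. The last two intersections have the form $\Hom(V,W_2)$ and $\Hom(W_1/W_3,V)$ for some subspaces $W_2,W_3\subseteq W_1$.

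For every $x\in V'\setminus gW_1$ we have $(\act{g}{\fh})x=gV$. Since $k>\rho$, there is such an $x$ in $V$. Hence $gV\subseteq\mathfrak aV\subseteq V+W_2$, which gives $W_2=W_1$.

If $x\in W_3$ were non-zero, we would have $gV\subseteq\mathfrak ax\subseteq W_1$. This is impossible, again since $k>\rho$, so $W_3=0$. Thus $\mathfrak a$ contains $\Hom(V,W_1)$ and $\Hom(W_1,V)$, and these generate $\mathfrak{sl}(V')$.
\end{proof}

\section{Finishing the proof of Theorem \ref{block}}

Case (1) follows from Propositions \ref{nonuniform} and \ref{cocompact}.

In case (2) we use induction on $n-k$. By case (1) we may assume that $n-k\ge k-1$. Then Lemma \ref{reduction} gives a block subgroup $H'\ge H$ of size $k'$, with $k<k'\le2k-2$, in which $\Gamma\cap H'$ is Zariski dense. By case (1), applied inside $H'$, this intersection is a lattice in $H'$. The inductive hypothesis now applies to $H'$.

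In case (3), Lemma \ref{cusp} gives an element $g\ne1$ of $\Gamma$ with $\rk(g-1)\le\lfloor k/2\rfloor\le k-2$. So we are in case (2). \qed

\section{Examples}\label{examples}

Let $F=\Q(\sqrt2)$ and $E=F(\sqrt[4]{2})$. Let $\Lambda_n$ be the group of integer points of the special unitary group of the hermitian form $x_1\bar x_1+\dots+x_n\bar x_n$ over $E/F$. It is a cocompact lattice in $\SL(n,\R)$, and the elements of $\Lambda_2\le\Lambda_n$ satisfy $\rk(g-1)\le2$. So Theorem \ref{block} applies to the finite index subgroups of $\Lambda_k$ whenever $4\le k<n$, and also when $(k,n)=(3,4)$. In particular, a Zariski dense subgroup of $\Lambda_n$ that contains one of them has finite index, although $\Lambda_n$ has no unipotent elements.

In general, every lattice in $\SL(k,\R)$, $k\ge3$, is commensurable with the integer points of $\SL(m,D)$ or of $\SU(m,D,h)$; see \cite{Mor}. Here $D$ is a division algebra of degree $d$, with $k=md$, and $h$ is a diagonal form that is hermitian for an involution of the second kind. There are two situations in which condition (2) of Theorem \ref{block} holds automatically.

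\begin{itemize}
\item If $m\ge2$ and $d\ge2$, the first coordinate gives a lattice in a block subgroup of size $d\le k-2$.
\item If $d=1$ and $k\ge4$, the first two coordinates give a lattice in a block subgroup of size $2\le k-2$.
\end{itemize}

Thus, for $k\ge3$, Theorem \ref{block} leaves open only the lattices with $m=1$ and those defined by anisotropic ternary hermitian forms over a field, and these only when $n\ge2k-1$.

\end{document}
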